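\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title[Uniformization below dimension two]{Uniformization below dimension two and the attainment of conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Stwo}{\mathbb{S}^2}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\wcap}{wcap}
\DeclareMathOperator{\ARCdim}{ARCdim}

\begin{document}

\begin{abstract}
We prove that every compact Ahlfors $Q$-regular metric space with $Q<2$ is quasisymmetrically equivalent to an inverse limit of graphs which is Ahlfors regular of the same dimension $Q$. This uniformizes all compact regular Loewner spaces of dimension less than two, and all boundaries of hyperbolic groups that attain a conformal dimension between one and two. For every $p\geq1$, we give a necessary and sufficient condition for a compact space to be quasisymmetrically equivalent to an Ahlfors $p$-regular one. We also show that Lindquist's critical exponent $Q_w'$ for weak capacity always equals the Ahlfors regular conformal dimension.
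\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Ahlfors regular metrics that are quasisymmetrically equivalent to a given compact metric space $Z$. The infimum of their dimensions is the Ahlfors regular conformal dimension $\ARCdim(Z)$. We study what an optimal metric looks like, when one exists, and how the infimum is detected by weak capacity.

Much of the interest in these questions comes from boundaries of Gromov hyperbolic groups. Bonk and Kleiner showed that an Ahlfors $2$-regular, linearly locally connected $2$-sphere is quasisymmetrically equivalent to $\Stwo$ \cite{BnK1}, and that a group boundary attaining a conformal dimension $Q>1$ is $Q$-Loewner \cite{BnK2}. Lindquist \cite{L2} characterized the same spheres by a bound on weak $2$-capacity. These results were aimed at Cannon's conjecture, a proof of which was recently announced in \cite{Op}.

In dimensions between one and two there are many Loewner spaces. Examples include boundaries of certain Fuchsian buildings \cite{BP}, Laakso spaces \cite{La}, and the spaces of \cite{CK2,CE,AER}. These can all be assembled from graphs by repeated subdivision and branching. Our main result says that every Ahlfors regular space of dimension less than two has such a structure, after a quasisymmetric change of metric that keeps the dimension fixed.

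To state it, we use a notion of Cheeger and Kleiner \cite{CK1}. A $t$-\emph{chain} is a finite sequence of points in which consecutive points are at distance at most $t$. A Lipschitz function $u\colon Z\to\R$ is \emph{Lipschitz light} if there is $C>0$ such that, for every $t>0$, each $t$-chain on which $u$ oscillates by at most $t$ has diameter at most $Ct$.

\begin{thm}\label{main}
Let $(Z,d)$ be a compact Ahlfors $Q$-regular metric space with $0<Q<2$. Then there is a metric $d'$ on $Z$ such that the identity $(Z,d)\to(Z,d')$ is quasisymmetric, $(Z,d')$ is Ahlfors $Q$-regular, and $(Z,d')$ admits a Lipschitz light function to $\R$. All constants depend only on $Q$ and the regularity constants of $(Z,d)$.
\end{thm}

No connectivity, self-similarity or Poincar\'e inequality is assumed. The statement fails for every $Q\geq2$: a suitable snowflake of $\Stwo$ is $Q$-regular, and every continuous function on $\Stwo$ is constant on some nondegenerate continuum.

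By \cite{CK1}, a compact space with a Lipschitz light function is bilipschitz equivalent to the limit of an admissible inverse system of graphs. We call such a limit a \emph{graph limit} and recall the definition in Section \ref{prelim}. Since Theorem \ref{main} does not increase the dimension, it applies to metrics that attain the conformal dimension.

\begin{cor}\label{models}
Let $1<Q<2$.
\begin{enumerate}
\item[(i)] A compact metric space is quasisymmetrically equivalent to an Ahlfors $Q$-regular space if and only if it is quasisymmetrically equivalent to an Ahlfors $Q$-regular graph limit.
\item[(ii)] Every compact $Q$-regular $Q$-Loewner space is quasisymmetrically equivalent to a $Q$-regular $Q$-Loewner graph limit.
\item[(iii)] The conclusion of {\normalfont(ii)} holds for the boundary of every hyperbolic group whose Ahlfors regular conformal dimension equals $Q$ and is attained.
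\end{enumerate}
\end{cor}

Lipschitz light functions were known on particular classes of spaces, including the standard Sierpi\'nski carpets \cite{Da} and quasiconformal trees \cite{FG}. Kwapisz \cite{Kw} proposed using a $p$-harmonic potential as a uniformizing coordinate on the carpet. Our proof redistributes a weight one scale at a time, as in the work of Keith and Laakso \cite{KL} and Carrasco Piaggio \cite{CP}. The new step is Lemma \ref{local}. If a Lipschitz function varies by at most $\epsilon$ along a chain of unit size, then a slab of thickness about $\epsilon$ has measure at least of order $\epsilon^{Q-1}$. The truncation familiar from Caccioppoli inequalities flattens this slab at a cost of order $\epsilon$. For $Q<2$ the saving exceeds the cost, and the difference pays for a function that does oscillate along the chain.

The conformal dimension need not be attained. This happens even for self-similar spaces with the Combinatorial Loewner Property \cite{AE}, and in particular for the Sierpi\'nski carpet \cite{CJQ}. The problem of characterizing attainment is discussed in \cite{AER}, where it is solved for symmetric Laakso-type spaces. Our second theorem gives a criterion for arbitrary spaces and exponents.

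Let $(Z,d)$ be $K$-uniformly perfect and let $p\geq1$. A \emph{timed chain} $\gamma$ consists of distinct points $z_0,\dots,z_k\in Z$, with $k\geq1$, and numbers $t_1,\dots,t_k>0$ with sum $1$. Its \emph{shadow} and its \emph{traffic} are the functions
\begin{equation*}
S_\gamma=\one_{B(z_0,\,2Kd(z_0,z_k))},\qquad
T_\gamma=\sum_{i=1}^k t_i^{1-p}\,\one_{\overline B(z_{i-1},\,d(z_{i-1},z_i))}.
\end{equation*}
A $(p,C)$-\emph{obstruction} is a finite list of timed chains $\gamma_j$, repetitions allowed, such that
\begin{equation*}
\sum_j S_{\gamma_j}(z)>C\sum_j T_{\gamma_j}(z)\qquad\text{for every }z\in Z.
\end{equation*}

\begin{thm}\label{dual}
Let $Z$ be a compact, uniformly perfect metric space and let $p\geq1$. Then $Z$ is quasisymmetrically equivalent to an Ahlfors $p$-regular space if and only if there is $C>0$ for which $Z$ has no $(p,C)$-obstruction.
\end{thm}

For example, take $n$ evenly spaced horizontal chains across the unit square, each with $n$ equal steps and equal times. Their total shadow is $n$ and their total traffic is $O(n^{p-1})$, so they rule out every $p<2$. This is the length--area argument, and Theorem \ref{dual} says that it is the only obstruction once chains of many sizes are allowed. The proof is a duality argument for the metric doubling measures of David and Semmes \cite{DS}. Convexity was used in a related attainment problem by Kajino and Murugan \cite{KM}. The theorem does not tell us how to find the obstructions in a given space.

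Our last theorem concerns the exponents $Q_w\leq Q_w'$ defined by weak capacity. Lindquist asked in \cite{L1} whether $Q_w$, or a similar exponent, is the conformal dimension. He proved in \cite{L2} that $Q_w'\leq\ARCdim$, with equality when the dimension is attained. We remove that hypothesis.

\begin{thm}\label{exponent}
Every compact, connected, Ahlfors regular metric space $Z$ satisfies $Q_w'(Z)=\ARCdim(Z)$.
\end{thm}

With \cite[Theorem 1.3]{L2}, this gives $Q_w=\ARCdim$ for every connected boundary of a hyperbolic group. Bourdon and Kleiner \cite{BdK} proved an analogous statement for $\ell_p$-cohomology on approximately self-similar spaces.

Section \ref{prelim} contains definitions and background. In Section \ref{modify} we modify a function and a weight on one ball, and then on one scale. Section \ref{unif} proves Theorem \ref{main} and Corollary \ref{models}, and Section \ref{other} proves Theorems \ref{dual} and \ref{exponent}.

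We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$ depending only on the fixed data, and $a\simeq b$ if also $b\lesssim a$.

\section{Preliminaries}\label{prelim}

\subsection{Basic notions}

All spaces have more than one point. Open and closed balls are written $B(x,r)$ and $\overline B(x,r)$, and $\osc_Eu=\sup_Eu-\inf_Eu$.

A space $Z$ is \emph{Ahlfors $Q$-regular} if it carries a Borel measure $\mu$ with $\mu(B(z,r))\simeq r^Q$ for all $z\in Z$ and $0<r\leq\diam Z$. It is $K$-\emph{uniformly perfect} if $B(z,r)\setminus B(z,r/K)\neq\emptyset$ for all $z\in Z$ and $0<r<\diam Z$. Regular spaces are doubling and uniformly perfect, and so are their quasisymmetric images. A nonzero finite measure $\nu$ is \emph{doubling} if $\nu(B(z,2r))\lesssim\nu(B(z,r))$ for all balls. A homeomorphism $f\colon(Z,d)\to(Z',d')$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ with
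\begin{equation*}
\frac{d'(f(x),f(y))}{d'(f(x),f(z))}\leq\eta\Bigl(\frac{d(x,y)}{d(x,z)}\Bigr)\qquad\text{whenever }x\neq z.
\end{equation*}
For these notions and for Loewner spaces we refer to \cite{He}.

\subsection{Graph limits}

An \emph{admissible inverse system} \cite{CK1} consists of an integer $m\geq2$, nonempty directed graphs $X_i$ for $i\in\mathbb Z$, and maps $X_{i+1}\to X_i$. After each edge of $X_i$ is cut into $m$ edges, the map must be simplicial, preserve directions, and be an isomorphism on every edge. Any two points must project into the same component of some $X_i$. The inverse limit is given the largest pseudometric in which the preimage of each closed vertex star of $X_i$ has diameter at most $2m^{-i}$. A \emph{graph limit} is the associated metric space.

\begin{thm}[{\cite[Theorem 1.11]{CK1}}]\label{CK}
A compact metric space with a Lipschitz light function to $\R$ is bilipschitz equivalent to a graph limit.
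\end{thm}

This is used only to pass from Theorem \ref{main} to Corollary \ref{models}.

\subsection{Metrics from measures}

The next lemma is standard; compare \cite{DS} and \cite[Chapter 14]{He}.

\begin{lemma}\label{metrize}
Let $\nu$ be a doubling measure on a compact, uniformly perfect space $(Z,d)$, let $p>0$, and put $D(x,y)=\nu(B(x,d(x,y)))^{1/p}$. Suppose that
\begin{equation}\label{chainineq}
D(z_0,z_k)\lesssim\sum_{i=1}^kD(z_{i-1},z_i)
\end{equation}
for all finite sequences of distinct points. Then there is a metric $d'\simeq D$, the identity $(Z,d)\to(Z,d')$ is quasisymmetric, and $(Z,d',\nu)$ is Ahlfors $p$-regular.
\end{lemma}

\begin{proof}
Doubling gives $D(x,y)\simeq D(y,x)$. Let $d'(x,y)$ be the infimum of the sums $\sum_i\bigl(D(z_{i-1},z_i)+D(z_i,z_{i-1})\bigr)$ over sequences from $x$ to $y$. By \eqref{chainineq} this is a metric comparable to $D$. As $\nu$ is doubling and $Z$ is uniformly perfect, there are $a,b>0$ with
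\begin{equation*}
(r/R)^a\lesssim\frac{\nu(B(x,r))}{\nu(B(x,R))}\lesssim(r/R)^b\qquad(0<r\leq R\leq\diam Z);
\end{equation*}
see \cite[Chapter 13]{He}. Hence the identity is quasisymmetric.

Let $B'$ be the $d'$-ball with center $x$ and radius $t\leq\diam(Z,d')$. Choose $y\in B'$ with $d(x,y)$ more than half its supremum over $B'$. Then $B'\subseteq B(x,2d(x,y))$, so $\nu(B')\lesssim d'(x,y)^p\leq t^p$. If $B'\neq Z$, choose $y\notin B'$ with $d(x,y)$ minimal. Then $B(x,d(x,y))\subseteq B'$, so $\nu(B')\gtrsim d'(x,y)^p\geq t^p$. If $B'=Z$, the lower bound follows from $D^p\leq\nu(Z)$.
\end{proof}

\subsection{Weak capacity and critical exponents}\label{wcapdefs}

This subsection is needed only for Theorem \ref{exponent}. Let $Z$ be compact, connected and Ahlfors regular, scaled so that $\diam Z<1$. Choose maximal $10^{-n}$-separated sets $Z_0\subseteq Z_1\subseteq\cdots$. The \emph{hyperbolic filling} has a vertex $v$ of level $n$ for each point of $Z_n$, and we identify $v$ with that point. Put $B_v=B(v,2\cdot10^{-n})$. Distinct vertices are adjacent if their levels differ by at most one and their balls meet.

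Let $U,V\subseteq Z$ be nonempty open sets at positive distance. A function $\tau$ from the vertices to $[0,1]$ is \emph{admissible} if its sum is at least $1$ along every bi-infinite path whose ends converge to points of $U$ and $V$. For $p>1$, set
\begin{equation*}
\wcap_p(U,V)=\inf_{\tau\text{ admissible}}\ \sup_{t>0}\ t^p\,\#\{v:\tau(v)>t\}.
\end{equation*}
Let $\varphi_p(t)$ be the supremum of $\wcap_p(U,V)$ over pairs with $\dist(U,V)\geq t\min(\diam U,\diam V)$. Then $Q_w$ is the infimum of the $p$ for which every $\wcap_p(U,V)$ is finite, and $Q_w'$ is the infimum of the $p$ for which some $\varphi_p(t)$ is finite. These exponents do not depend on the filling \cite[Theorem 1.4]{L1}, or on using vertices in place of edges \cite[Lemma 3.1]{L2}. If $\varphi_p(t)$ is finite for one $t>0$, it is finite for all $t>0$ \cite[Theorem 4.2]{L2}.

For a vertex $v$ of level $n$, let $\Gamma_k(v)$ be the family of simple paths in level $n+k$ that start in $B(v,10^{-n})$ and end outside $B(v,10\cdot10^{-n})$. Its modulus $\Mod_q\Gamma_k(v)$ is the infimum of $\sum\sigma^q$ over functions $\sigma\geq0$ on that level whose sum along each such path is at least $1$. Put $M_{q,k}=\sup_v\Mod_q\Gamma_k(v)$, which is finite because $Z$ is doubling. We use the following result in the form stated in \cite[Section 1]{Mu}.

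\begin{thm}[{\cite[Theorem 1.3]{CP}}]\label{carrasco}
$\ARCdim(Z)=\inf\{q>0:\liminf_kM_{q,k}=0\}$.
\end{thm}

\section{Modification lemmas}\label{modify}

In this section and the next, $(Z,d,\mu)$ is compact and Ahlfors $Q$-regular with $0<Q<2$ and $\diam Z=1$. We embed $Z$ isometrically in a Banach space $Y$ and view $\mu$ as a measure on $Y$. Balls are taken in $Y$, while chains always lie in $Z$. For $u\colon Y\to\R$, write
\begin{equation*}
\Lip u(y)=\limsup_{y'\to y}\frac{|u(y')-u(y)|}{\|y'-y\|}.
\end{equation*}

\begin{defn}
A \emph{pair} $(u,w)$ consists of a Lipschitz function $u\colon Y\to\R$ and a continuous function $w\colon Y\to(0,\infty)$ with $\Lip u\leq w$ everywhere. A chain \emph{crosses} $(x,r)$ if it lies in $B(x,3r)$, starts in $B(x,r)$, and ends outside $B(x,2r)$.
\end{defn}

Balls in $Y$ are convex. So if $(u,w)$ is a pair and $w\leq A$ on a ball, then $u$ is $A$-Lipschitz on that ball.

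\subsection{Modification on one ball}

We first need a function that oscillates along all chains of one fixed size.

\begin{lemma}\label{nagata}
There is $L\geq1$ such that for every $s>0$ there is a $1$-Lipschitz function $g\colon Y\to[0,s]$ with $\osc_\gamma g=s$ for every $s$-chain $\gamma$ of diameter at least $Ls$.
\end{lemma}

\begin{proof}
The Nagata dimension of a metric space is at most its Assouad dimension \cite{LR}. It is an integer, so for $Z$ it is at most $1$. By \cite[Proposition 2.5]{LS}, this means that there is $c>0$ with the following property. For every $s>0$, the space $Z$ is covered by two families $\mathcal B_0,\mathcal B_1$ of sets of diameter at most $cs$, and points in different members of the same family are more than $3s$ apart.

Let $E$ be the union of $\mathcal B_0$ and put $g=\min(s,\dist(\cdot,E))$. An $s$-chain that misses $E$ stays in one member of $\mathcal B_1$. An $s$-chain on which $g<s$ stays within distance $s$ of one member of $\mathcal B_0$. Hence $g$ takes both values $0$ and $s$ on every $s$-chain of diameter at least $(c+3)s$.
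\end{proof}

\begin{lemma}[Main Lemma]\label{local}
For all $A\geq1$ and $\delta\in(0,1]$ there is $\rho=\rho(A,\delta)\in(0,\delta]$ with the following property. Let $x\in Z$, $0<r\leq1$ and $m>0$, and let $(u,w)$ be a pair with $m\leq w\leq Am$ on $B(x,7r)$. Then there is a pair $(u',w')$, equal to $(u,w)$ outside $B(x,6r)$, such that
\begin{enumerate}
\item[(i)] $|u'-u|\leq\delta mr$;
\item[(ii)] $1/2\leq w'/w\leq2$, and $\log(w'/w)$ is $(\rho r)^{-1}$-Lipschitz;
\item[(iii)] $\int_{B(x,6r)}(w')^Q\,d\mu=\int_{B(x,6r)}w^Q\,d\mu$;
\item[(iv)] $\osc_\gamma u'\geq\rho mr$ for every $\rho r$-chain $\gamma$ crossing $(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
After rescaling the metric, the measure and the pair, we may assume $r=m=1$. We will choose a large $H$ depending on $A$ and $\delta$, and then $\epsilon\in(0,\delta/10)$ depending on $H$, $A$ and $\delta$. Given these, set
\begin{equation*}
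s=\frac{\epsilon^2}{2LA},\qquad\rho=\frac s5,
\end{equation*}
so that
\begin{equation}\label{schoice}
s(1+A/\epsilon)\leq\epsilon\qquad\text{and}\qquad\rho\leq Ls\leq\epsilon/A.
\end{equation}

\emph{Step 1: heavy levels.} Divide $\R$ into the intervals $[j\epsilon,(j+1)\epsilon)$, $j\in\mathbb Z$. Call such an interval $I$ \emph{heavy} if $\mu(B(x,4)\cap u^{-1}(I))\geq H\epsilon$. Let $J$ be the union of the heavy intervals and $\ell$ its length. Then
\begin{equation}\label{heavy}
H\ell\leq\mu\bigl(B(x,4)\cap u^{-1}(J)\bigr)\lesssim1.
\end{equation}
Our first requirement on $H$ is that this forces $14\ell\leq\min(\delta,1/4)$.

If $J=\emptyset$, put $(u',w')=(u,w)$ and $\chi=F=0$, and go to Step 4. Otherwise $\ell\geq\epsilon$. Choose a $1/\epsilon$-Lipschitz function $\chi\colon\R\to[0,1]$ which is $1$ within distance $5\epsilon$ of $J$ and $0$ at distance at least $6\epsilon$ from $J$. Put $F(t)=\int_{-\infty}^t\chi$. Then $0\leq F\leq13\ell$.

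\emph{Step 2: the new function.} Let $\phi,\psi\colon Y\to[0,1]$ be $1$-Lipschitz, with $\phi=1$ on $B(x,4)$ and $\phi=0$ outside $B(x,5)$, and with $\psi=1$ on $\overline B(x,5)$ and $\psi=0$ outside $B(x,6)$. The function $h=\phi\cdot(\chi\circ u)$ takes values in $[0,1]$ and is $(1+A/\epsilon)$-Lipschitz. With $g$ from Lemma \ref{nagata} at scale $s$, define
\begin{equation*}
u'=u-\phi\cdot(F\circ u)+\tfrac14hg.
\end{equation*}
This is Lipschitz and $|u'-u|\leq13\ell+s/4\leq14\ell$, which gives (i).

Fix $y\in\overline B(x,5)$ and write
\begin{equation*}
u-\phi\cdot(F\circ u)=\bigl(u-\phi(y)F\circ u\bigr)-(\phi-\phi(y))\cdot(F\circ u).
\end{equation*}
The first term is a $C^1$ function of $u$ whose derivative at $u(y)$ is $1-h(y)\geq0$. The second has pointwise Lipschitz constant at most $13\ell$ at $y$. By \eqref{schoice} we also have $\Lip(hg)(y)\leq h(y)+\epsilon$. Since $w(y)\geq1$ and $\epsilon\leq\ell$,
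\begin{equation}\label{lipnew}
\Lip u'(y)\leq(1-h(y))w(y)+\tfrac14h(y)+14\ell\leq w(y)\bigl(1-\tfrac12h(y)+14\ell\bigr).
\end{equation}
Outside $\overline B(x,5)$ we have $\Lip u'=\Lip u\leq w$.

\emph{Step 3: the new weight.} For $14\ell\leq t\leq1/2$, put
\begin{equation*}
w_t=w\cdot\bigl(1-\tfrac12h+t\psi\bigr).
\end{equation*}
By \eqref{lipnew}, $(u',w_t)$ is a pair. The ratio $w_t/w$ lies in $[1/2,3/2]$ and is $(1+A/\epsilon)$-Lipschitz. Its logarithm is therefore $2/s$-Lipschitz, so each $w_t$ satisfies (ii).

For $t=1/2$ we have $w_t\geq w$. Now let $t=14\ell\leq1/4$. On $B(x,4)\cap u^{-1}(J)$ we have $h=1$, and so $w_t\leq\frac34w$. On the rest of $B(x,6)$,
\begin{equation*}
w_t^Q-w^Q\leq A^2\bigl((1+t)^2-1\bigr)\leq42A^2\ell.
\end{equation*}
Using $w\geq1$ and \eqref{heavy}, we get
\begin{equation*}
\int_{B(x,6)}(w_t^Q-w^Q)\,d\mu\leq\ell\Bigl(42A^2\mu(B(x,6))-\bigl(1-(3/4)^Q\bigr)H\Bigr).
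\end{equation*}
Our second requirement on $H$ is that the right side is negative; this is possible because $\mu(B(x,6))\lesssim1$. By continuity, there is $t\in[14\ell,1/2]$ for which $w'=w_t$ satisfies (iii).

\emph{Step 4: oscillation.} Suppose that $\gamma$ is a $\rho$-chain crossing $(x,1)$ with $\osc_\gamma u'<\rho$. Put $\Theta(t)=t-F(t)$, so that $\Theta'=1-\chi$. On $B(x,4)$ we have
\begin{equation}\label{inner}
u'=\Theta\circ u+\tfrac14(\chi\circ u)g.
\end{equation}

First assume that $\dist(u(z),J)\leq3\epsilon$ for some $z\in\gamma$. One end of $\gamma$ is at distance more than $1/2$ from $z$. Follow $\gamma$ from $z$ towards that end, stopping at the first point whose distance from $z$ is at least $\epsilon/A$. By \eqref{schoice}, this gives an $s$-chain of diameter at least $Ls$ inside $\overline B(z,2\epsilon/A)$. On it, $u$ takes values in $[u(z)-2\epsilon,u(z)+2\epsilon]$, where $\chi=1$ and $\Theta$ is constant. By \eqref{inner} and Lemma \ref{nagata}, the oscillation of $u'$ on this subchain is $s/4>\rho$, a contradiction.

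So every value of $u$ on $\gamma$ is more than $3\epsilon$ from $J$. Consecutive values differ by at most $A\rho\leq\epsilon$. Hence the smallest interval $I$ containing $u(\gamma)$ satisfies $\dist(I,J)>2\epsilon$, and $\chi$ vanishes on $I$ except within $4\epsilon$ of its endpoints. By \eqref{inner},
\begin{equation*}
|I|-8\epsilon\leq\int_I(1-\chi)=\osc_\gamma(\Theta\circ u)\leq\rho+s/4\leq\epsilon.
\end{equation*}
Thus the $\epsilon$-neighborhood $I^*$ of $I$ has length at most $11\epsilon$ and misses $J$. It meets at most $12$ of our intervals, none of them heavy, so
\begin{equation*}
\mu\bigl(B(x,4)\cap u^{-1}(I^*)\bigr)\leq12H\epsilon.
\end{equation*}
On the other hand, the distance to $x$ passes from below $1$ to at least $2$ along $\gamma$, in steps of at most $\epsilon/A$. We can therefore find $\gtrsim A/\epsilon$ disjoint balls of radius $\epsilon/A$ centered on $\gamma$. They all lie in $B(x,4)\cap u^{-1}(I^*)$. By Ahlfors regularity,
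\begin{equation*}
(\epsilon/A)^{Q-1}\lesssim H\epsilon.
\end{equation*}
Since $Q<2$, we can choose $\epsilon$ so small that this is false. This proves (iv).
\end{proof}

\subsection{Modification on one scale}

As $Z$ is doubling, there is $N\geq1$ such that every $r$-separated subset of $Z$ can be partitioned into $N$ sets that are $20r$-separated. For $E\subseteq Y$, let $E^t$ denote the open $t$-neighborhood of $E$. Two measures $\nu,\nu'$ are $t$-\emph{close} if $\nu(E)\leq\nu'(E^t)$ and $\nu'(E)\leq\nu(E^t)$ for all Borel sets $E$. Under successive changes of a measure, these distances add.

\begin{lemma}\label{scale}
There are $\rho,\kappa\in(0,1]$ with the following property. Let $0<r\leq1$, let $P\subseteq Z$ be $r$-separated, and let $(u,w)$ be a pair such that $\log w$ is $(20r)^{-1}$-Lipschitz. Then there is a pair $(u',w')$ such that
\begin{enumerate}
\item[(i)] $|u'-u|\leq rw$;
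\item[(ii)] $2^{-N}\leq w'/w\leq2^N$, and $\log(w'/w)$ is $N(\rho r)^{-1}$-Lipschitz;
\item[(iii)] $(w')^Q\mu$ and $w^Q\mu$ are $12Nr$-close;
\item[(iv)] $\osc_\gamma u'\geq2\kappa rw(x)$ for every $x\in P$ and every $\rho r$-chain $\gamma$ crossing $(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A=4^{N+1}$ and $\delta_1=1$. Using Lemma \ref{local}, define $\rho_i=\rho(A,\delta_i)$ and $\delta_{i+1}=\rho_i/16$. Then $\delta_{i+1}\leq\delta_i/16$ and the $\rho_i$ decrease. Set $\rho=\rho_N$ and $\kappa=2^{-N-3}\rho$.

Partition $P$ into $20r$-separated sets $P_1,\dots,P_N$, and put $m_x=2^{-N-1}w(x)$ for $x\in P$. We change the pair in $N$ rounds. In round $i$ we apply Lemma \ref{local} at each $x\in P_i$, with $\delta=\delta_i$ and $m=m_x$. The balls $B(x,7r)$ used in one round are at positive distance from one another, so a round changes the weight at any point by a factor between $1/2$ and $2$. The original weight satisfies
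\begin{equation}\label{harnack}
w(x)/2\leq w\leq2w(x)\qquad\text{on }B(x,10r).
\end{equation}
Hence the current weight always lies between $m_x$ and $Am_x$ on $B(x,7r)$, as Lemma \ref{local} requires. Let $(u',w')$ be the final pair.

If $y\in B(x,6r)$, then $m_x\leq w(y)/2$. Since $\sum_i\delta_i\leq2$, this gives (i). Property (ii) follows by adding the logarithms from the $N$ rounds. Each round changes the measure only inside disjoint balls of radius $6r$ and preserves the mass of each ball, which gives (iii).

For (iv), let $x\in P_i$. After round $i$, the oscillation on $\gamma$ is at least $\rho_im_xr$. Later changes on $B(x,3r)$ come from points $x'\in B(x,9r)$, for which $m_{x'}\leq2m_x$ by \eqref{harnack}. At any point of $\gamma$ they amount to at most
\begin{equation*}
2m_xr\sum_{j>i}\delta_j\leq4\delta_{i+1}m_xr=\tfrac14\rho_im_xr.
\end{equation*}
Thus $\osc_\gamma u'\geq\frac12\rho_im_xr\geq2\kappa rw(x)$.
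\end{proof}

\section{Uniformization by graph limits}\label{unif}

\begin{proof}[Proof of Theorem \ref{main}]
Take $N,\rho,\kappa$ from Lemma \ref{scale}. Fix $\lambda>0$ so small that
\begin{equation}\label{lambda}
\frac1{20}+\frac N\rho\leq\frac1{20\lambda},\qquad2^{N+3}\lambda\leq\kappa,\qquad100N\lambda\leq1.
\end{equation}
Put $r_n=\lambda^n$ and let $P^n$ be a maximal $r_n$-separated subset of $Z$. Start with $(u_0,w_0)=(0,1)$, and obtain $(u_{n+1},w_{n+1})$ by applying Lemma \ref{scale} to $(u_n,w_n)$ with $r=r_n$ and $P=P^n$. By induction and the first inequality in \eqref{lambda}, $\log w_n$ is $(20r_n)^{-1}$-Lipschitz, so the construction can always be continued. In particular, \eqref{harnack} holds for $w_n$ at scale $r_n$.

\emph{The limit function.} We have $|u_{n+1}-u_n|\leq r_nw_n$ and $r_{n+1}w_{n+1}\leq2^N\lambda\,r_nw_n$. Hence $u_n$ converges uniformly to a function $u$, and
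\begin{equation*}
|u-u_n|\leq2r_nw_n,\qquad|u-u_{n+1}|\leq2^{N+1}\lambda\,r_nw_n\leq\tfrac14\kappa r_nw_n.
\end{equation*}
The first bound, $\Lip u_n\leq w_n$ and \eqref{harnack} give
\begin{equation}\label{upper}
|u(x)-u(y)|\leq8r_nw_n(x)\qquad\text{if }x,y\in Z\text{ and }d(x,y)\leq r_n.
\end{equation}
The second bound, Lemma \ref{scale}(iv) and \eqref{harnack} give
\begin{equation}\label{lower}
\osc_\gamma u\geq\kappa r_nw_n(x)\qquad\text{if }x\in P^n\text{ and }\gamma\text{ is a }\rho r_n\text{-chain crossing }(x,r_n).
\end{equation}

\emph{The limit measure.} The measures $\mu_n=w_n^Q\mu$ on $Z$ all have the same mass. Let $\nu$ be a weak limit of a subsequence. We have $12N\sum_{j>n}r_j\leq r_n/4$, so Lemma \ref{scale}(iii) shows that $\mu_k$ and $\mu_{n+1}$ are $r_n/4$-close for all $k>n$. For $x\in Z$ this gives
\begin{equation*}
\mu_{n+1}(B(x,r_n/4))\leq\mu_k(\overline B(x,r_n/2)),\qquad\mu_k(B(x,r_n))\leq\mu_{n+1}(B(x,2r_n)).
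\end{equation*}
Both inequalities pass to the weak limit. Since $w_{n+1}\simeq w_n(x)$ on $B(x,2r_n)$, we conclude that
\begin{equation}\label{mass}
\nu(B(x,r_n))\simeq\bigl(r_nw_n(x)\bigr)^Q\qquad(x\in Z,\ n\geq0).
\end{equation}
The right sides for $n$ and $n+1$ are comparable, so $\nu$ is doubling. Put
\begin{equation*}
D(x,y)=\nu(B(x,d(x,y)))^{1/Q}.
\end{equation*}
Choosing $n$ with $r_{n+1}<d(x,y)\leq r_n$ in \eqref{upper} and \eqref{mass}, we obtain
\begin{equation}\label{lipD}
|u(x)-u(y)|\lesssim D(x,y)\qquad(x,y\in Z).
\end{equation}

\emph{The chain estimate.} We claim that every finite sequence $\gamma=(z_0,\dots,z_k)$ in $Z$ satisfies
\begin{equation}\label{key}
D(z_0,z_k)\lesssim\max_iD(z_{i-1},z_i)+\osc_\gamma u.
\end{equation}
We may assume $z_0\neq z_k$. Choose $n\geq1$ with $3r_n\leq d(z_0,z_k)<3r_{n-1}$, and choose $x\in P^n$ with $d(x,z_0)<r_n$. By \eqref{mass} and doubling, $D(z_0,z_k)\simeq r_nw_n(x)$. Since $d(x,z_k)\geq2r_n$, there is a first index $j$ with $z_j\notin B(x,2r_n)$.

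Suppose that $d(z_{i-1},z_i)>\rho r_n$ for some $i\leq j$. As $z_{i-1}\in B(x,2r_n)$, doubling gives $D(z_{i-1},z_i)\gtrsim r_nw_n(x)$. If there is no such $i$, then $(z_0,\dots,z_j)$ is a $\rho r_n$-chain crossing $(x,r_n)$, and \eqref{lower} gives $\osc_\gamma u\gtrsim r_nw_n(x)$. This proves \eqref{key}.

\emph{Conclusion.} By \eqref{lipD}, $\osc_\gamma u\lesssim\sum_iD(z_{i-1},z_i)$. So \eqref{key} implies \eqref{chainineq}. Lemma \ref{metrize} now gives an Ahlfors $Q$-regular metric $d'\simeq D$ for which the identity is quasisymmetric. In this metric $u$ is Lipschitz by \eqref{lipD}. Applying \eqref{key} to subchains shows that $u$ is Lipschitz light.
\end{proof}

\begin{proof}[Proof of Corollary \ref{models}]
Part (i) follows from Theorems \ref{main} and \ref{CK}, since bilipschitz maps preserve Ahlfors $Q$-regularity. By Tyson's theorem \cite{Ty}, a quasisymmetric homeomorphism between compact Ahlfors $Q$-regular spaces with $Q>1$ preserves the $Q$-Loewner property. This gives (ii). By \cite[Theorem 1.3]{BnK2}, the boundary of a hyperbolic group is $Q$-Loewner in any metric attaining a conformal dimension $Q>1$. So (iii) follows from (ii).
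\end{proof}

\begin{remark}
Suppose that $Z$ has bounded turning, that is, any two points lie in a continuum of diameter comparable to their distance. This property is preserved by quasisymmetric maps. Since $u$ is Lipschitz light, we then have
\begin{equation*}
d'(x,y)\simeq\inf\{\osc_Eu:E\text{ is a continuum containing }x\text{ and }y\}.
\end{equation*}
So if such a space attains a conformal dimension less than two, a single real function determines an optimal metric.
\end{remark}

\section{Attainment and critical exponents}\label{other}

\subsection*{The attainment criterion}

\begin{proof}[Proof of Theorem \ref{dual}]
Suppose that the identity $(Z,d)\to(Z,d')$ is $\eta$-quasisymmetric and that $(Z,d',\nu)$ is Ahlfors $p$-regular. Let $x\neq y$. The $d$-ball $B(x,2Kd(x,y))$ lies in the closed $d'$-ball about $x$ of radius $\eta(2K)d'(x,y)$. The $d$-ball $\overline B(x,d(x,y))$ contains the open $d'$-ball about $x$ of radius $d'(x,y)/\eta(1)$. By the triangle inequality and Jensen's inequality, every timed chain therefore satisfies
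\begin{equation*}
\int S_\gamma\,d\nu\lesssim d'(z_0,z_k)^p\leq\sum_it_i^{1-p}d'(z_{i-1},z_i)^p\lesssim\int T_\gamma\,d\nu.
\end{equation*}
Integrating the defining inequality shows that there is no $(p,C)$-obstruction for large $C$.

Conversely, suppose that there is no $(p,C)$-obstruction. The functions $f_\gamma=S_\gamma-CT_\gamma$ are bounded and lower semicontinuous. Let $\mathcal K$ be the convex cone of continuous functions on $Z$ that are bounded above by a finite sum $\sum_ja_jf_{\gamma_j}$ with $a_j\geq0$. This cone contains no strictly positive function. Otherwise, by compactness, such a sum would have a positive lower bound. We could then make the $a_j$ rational and clear denominators, obtaining an obstruction.

The strictly positive continuous functions form an open convex cone. By the Hahn--Banach and Riesz theorems, there is a probability measure $\nu$ with $\int f\,d\nu\leq0$ for all $f\in\mathcal K$. Each $f_\gamma$ is an increasing limit of continuous functions, so
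\begin{equation}\label{separate}
\int S_\gamma\,d\nu\leq C\int T_\gamma\,d\nu\qquad\text{for every timed chain }\gamma.
\end{equation}

Given $x\in Z$ and $0<r<\diam Z$, choose $y$ with $r/K\leq d(x,y)<r$. For the one-step chain $(x,y)$, inequality \eqref{separate} gives $\nu(B(x,2r))\leq C\nu(B(x,r))$. Hence $\nu$ is doubling, and every ball has positive measure.

Now let $z_0,\dots,z_k$ be distinct points. Put $a_i=\nu(\overline B(z_{i-1},d(z_{i-1},z_i)))^{1/p}$ and $t_i=a_i/\sum_ja_j$. Then $\int T_\gamma\,d\nu=(\sum_ia_i)^p$, and \eqref{separate} gives
\begin{equation*}
\nu(B(z_0,d(z_0,z_k)))^{1/p}\leq C^{1/p}\sum_ia_i.
\end{equation*}
As $\nu$ is doubling, this is \eqref{chainineq}. Lemma \ref{metrize} completes the proof.
\end{proof}

\subsection*{The weak capacity exponent}

\begin{proof}[Proof of Theorem \ref{exponent}]
We use the notation of Section \ref{wcapdefs}, and let $\mu$ be an Ahlfors $\alpha$-regular measure on $Z$. The inequality $Q_w'\leq\ARCdim$ is \cite[Proposition 3.9]{L2}. For the other direction, suppose that $\varphi_p$ is finite and let $q>p$. By Theorem \ref{carrasco}, it suffices to show that $M_{q,k}\to0$.

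Fix a large integer $n_0$. Implicit constants below do not depend on it. Let $k>n_0$, let $v$ be a vertex of level $n$ with $\Gamma_k(v)\neq\emptyset$, and put $r=10^{-n}$. The sets $U=B(v,3r)$ and $V=Z\setminus\overline B(v,8r)$ satisfy $\wcap_p(U,V)\leq\varphi_p(1/2)$. So they have an admissible $\tau\leq1$ with $\#\{\tau>t\}\lesssim t^{-p}$. As $q>p$, it follows that $\sum\tau^q\lesssim1$.

Let $a_l$ be the $\ell^q$-norm of $\tau$ on level $l$, and put
\begin{equation*}
b_l=\sum_{j\geq0}10^{-j\alpha/q}a_{l+j}.
\end{equation*}
By Minkowski's inequality, $\sum_lb_l^q\lesssim1$. Hence there is a level $l=n+m$, with $1\leq m\leq n_0$, such that $a_l^q\leq b_l^q\lesssim1/n_0$.

Let $y$ be a vertex of level $l$. Choose $z\in B(y,10^{-l})$ at random according to $\mu$. Let $y_0=y$, and for $j\geq1$ let $y_j$ be a vertex of level $l+j$ nearest to $z$, with ties broken by a fixed ordering. Then $(y_j)$ is a path converging to $z$. A given vertex equals $y_j$ with probability $\lesssim10^{-j\alpha}$. By Jensen's inequality, the expected value of $\sum_j\tau(y_j)$ is $\lesssim b_l$. So if $n_0$ is large, every vertex $y$ of level $l$ is joined to a point of $B(y,10^{-l})$ by a path of $\tau$-length at most $1/4$.

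Let $\sigma$ be the restriction of $2\tau$ to level $l$. By the admissibility of $\tau$, the sum of $\sigma$ is at least $1$ along every simple path in level $l$ from $B(v,2r)$ to the complement of $B(v,9r)$. Also $\sum\sigma^q\lesssim1/n_0$.

For each vertex $y$ of level $l$, choose $\sigma_y$ realizing $\Mod_q\Gamma_{k-m}(y)$. By stopping paths when they first leave $B(y,10\cdot10^{-l})$, we may take $\sigma_y$ to be supported in $B(y,11\cdot10^{-l})$. These supports have bounded overlap. On level $n+k$, define
\begin{equation*}
\widetilde\sigma=\max_y\sigma(y)\sigma_y,\qquad\text{so that}\qquad\sum\widetilde\sigma^q\lesssim M_{q,k-m}/n_0.
\end{equation*}

Let $\gamma\in\Gamma_k(v)$, and let $W$ be the set of vertices $y$ of level $l$ for which $B(y,10^{-l})$ contains a vertex of $\gamma$. Consecutive vertices of $\gamma$ are less than $10^{-l}$ apart. Hence $W$ contains a simple path from $B(v,2r)$ to the complement of $B(v,9r)$. Since $\diam\gamma\geq9r>20\cdot10^{-l}$, for each $y\in W$ some subpath of $\gamma$, possibly reversed, belongs to $\Gamma_{k-m}(y)$. By bounded overlap,
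\begin{equation*}
\sum_\gamma\widetilde\sigma\gtrsim\sum_{y\in W}\sigma(y)\sum_\gamma\sigma_y\geq1.
\end{equation*}
Taking the supremum over $v$, we obtain
\begin{equation*}
M_{q,k}\leq\frac{C}{n_0}\max_{1\leq m\leq n_0}M_{q,k-m}\qquad(k>n_0),
\end{equation*}
with $C$ independent of $n_0$ and $k$. Choosing $n_0\geq2C$ gives $M_{q,k}\to0$.
\end{proof}

\end{document}
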